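\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\free}{\mathrm{free}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{coralpha}[thmalpha]{Corollary}
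\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Strong convergence to the left--right regular representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let one tuple of independent Haar unitaries act on $\M_N$ by both left and right multiplication. We prove that the resulting representations of $\F_r\times\F_r$ converge strongly to the left--right regular representation on $\ell^2(\F_r)$, and we identify all outlying eigenvalues, with their multiplicities and eigenvectors. This proves the random Akemann--Ostrand conjecture of Hayes, Jekel and Kunnawalkam Elayavalli, and removes the operator norm cutoff from its statement. The result follows from a strong convergence theorem for covariance polynomials in a single GUE tuple and its transpose, acting on any number of tensor legs.
\end{abstract}

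\maketitle

\section*{Introduction}

A sequence of matrix tuples \emph{converges strongly} to a tuple of operators when the norm of every non-commutative polynomial converges. Haagerup and Thorbj{\o}rnsen \cite{HT05} proved this for independent GUE matrices, and Collins and Male \cite{CM14} for independent Haar unitaries $U=(U_1,\dots,U_r)$. Two extensions to tensor products have been especially influential. In the first, the two tensor legs carry independent samples $U\otimes1$ and $1\otimes V$. Hayes \cite{Hay22} reduced the Peterson--Thom conjecture to this case, which now has several proofs \cite{BeCa22,BC23,MdlS24,Par24,CGVvH24}. In the second, the legs carry the same sample but move in step, as in $U_i\otimes\overline{U_i}$. This is the setting of random quantum expanders \cite{Has07,Pis14}, where strong convergence off the invariant vectors is due to Bordenave and Collins \cite{BC24}.

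We study the case that contains both: the legs carry the same sample and move separately. Write $U(g)$ for the value at $U$ of a word $g\in\F_r$, and give $\M_N$ the inner product of the normalized trace. We compare the representations of $\F_r\times\F_r$ on $\M_N$ and on $\ell^2(\F_r)$ given by
\[
\beta_N(g,h)A=U(g)AU(h)^*,\qquad \beta(g,h)\delta_x=\delta_{gxh^{-1}}.
\]
For $\alpha\in\C[\F_r\times\F_r]$, let $\norm{\alpha}_{\min}$ and $\Spec_{\min}(\alpha)$ be the norm and spectrum in $\mathrm{C}^*_\lambda(\F_r)\otimes_{\min}\mathrm{C}^*_\lambda(\F_r)$. This algebra describes the bulk of the spectrum of $\beta_N(\alpha)$. There can also be outliers, because the polynomials in $U$ form an approximate copy of $\beta$ inside $\beta_N$.

Hayes, Jekel and Kunnawalkam Elayavalli \cite[Conjecture 1.1]{HJKE26} conjectured that there is no other source of outliers. Let $\mathcal{E}_{N,R}\subseteq\M_N$ be the span of the $U(g)$ with $|g|\leq R$. Their conjecture says that almost surely, for every $L>0$,
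\begin{equation}\label{eq:conjecture}
\inf_R\,\limsup_{N\to\infty}\,\sup\left\{\norm{\beta_N(\alpha)A}_2: A\perp\mathcal{E}_{N,R},\ \norm{A}_2\leq1,\ \norm{A}\leq L\right\}\leq\norm{\alpha}_{\min}.\tag{AO}
\end{equation}
It is a random matrix form of the theorem of Akemann and Ostrand \cite{AO75}, and it is shown in \cite{HJKE26} to imply the Peterson--Thom property. Our first theorem proves \eqref{eq:conjecture} with no cutoff $L$ and determines the outliers completely.

\begin{thmalpha}[Random Akemann--Ostrand property; see \S\ref{subsec:AO}]\label{thm:A}
Let $r\geq2$. Almost surely, the following hold for every $\alpha\in\C[\F_r\times\F_r]$.
\begin{enumerate}[(1)]
\item $\lim_{N\to\infty}\norm{\beta_N(\alpha)}=\norm{\beta(\alpha)}$.
\item $\lim_{R\to\infty}\lim_{N\to\infty}\norm[\big]{\beta_N(\alpha)|_{\mathcal{E}_{N,R}^\perp}}=\norm{\alpha}_{\min}$.
\item If $\alpha=\alpha^*$, then $\Spec\beta_N(\alpha)\to\Spec\beta(\alpha)$ in Hausdorff distance. Each $z\in\Spec\beta(\alpha)\setminus\Spec_{\min}(\alpha)$ is an isolated eigenvalue of some finite multiplicity $m$. For each small $\varepsilon>0$ and all large $N$, exactly $m$ eigenvalues of $\beta_N(\alpha)$ lie in $(z-\varepsilon,z+\varepsilon)$.
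\end{enumerate}
\end{thmalpha}

Norms of polynomials in the left and right actions do not detect multiplicities, so (1) alone does not give (2) or (3). To get past this we use an idea of Jekel, Lee, Nelson and Pi \cite{JLNP25}. They treat the covariance map $\eta(A)=\E[XAX]$ of a Gaussian matrix as one more variable of the model, and call the resulting expressions \emph{covariance polynomials}. They then control these expressions by replacing $\eta$ with an average over independent copies of $X$. In their work, $\eta$ is applied to polynomials and the output is a matrix. We leave its argument open, so that a covariance polynomial becomes an operator on the Hilbert space $\M_N$. For the GUE, $\eta$ is the projection onto $\C1$. Consequently the projection onto $\mathcal{E}_{N,R}$ is asymptotically a covariance polynomial, and \eqref{eq:conjecture} becomes a statement of strong convergence.

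We prove this strong convergence on any number $k$ of legs. Give each leg of $(\C^N)^{\otimes k}$ a sign. One GUE tuple $X^{(N)}$ acts on every positive leg, its transpose acts on every negative leg, and a covariance operator acts on every pair of legs with opposite signs. A \emph{matching} $\mu$ is a partition of the legs into singletons and pairs with opposite signs. It determines a limiting model $P(s;\mu)$ with one Fock space for each block. The two legs of a pair act on their common Fock space by left and right semicircular operators (Definition \ref{def:limit}).

\begin{thmalpha}[Strong convergence on tensor powers; see Theorem \ref{thm:strong} and Corollary \ref{cor:Haar}]\label{thm:B}
Almost surely, every covariance polynomial $P$ satisfies
\[
\lim_{N\to\infty}\norm{P(X^{(N)})}=\max_\mu\norm{P(s;\mu)}.
\]
The same holds for Haar unitaries, with the left and right regular representations in place of the semicircular operators.
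\end{thmalpha}

The main theorems of \cite{JLNP25} and the estimates of \cite{BBvH2023} behind them do not give this. They need a small Choi matrix, whereas the Choi matrix of $X_i\otimes1$ has norm $1$. We treat ordinary polynomials by the moment method instead. We sort the pairings in the Wick expansion by a \emph{skeleton}, whose size is at most linear in the power of $1/N$ that the pairing carries. The sum over all pairings with a given skeleton is exactly a matrix coefficient of a product of operators, and all factors away from the skeleton are copies of the operators $P(s;\mu)$. Thus no cancellation among the coefficients of $P$ is lost.

Reducing a surface diagram by deleting trivial chords and merging parallel ones is a classical device; compare \cite{CMS09,FS10}, and \cite{MN04} for the annulus. Bounding the terms of a moment expansion by norms of free operators is also the strategy of \cite{BC23,Par24}. The new point is the treatment of parallel chords that join two different legs, which is where the left--right representation appears. The proof uses no earlier strong convergence theorem.

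Theorem \ref{thm:A} describes the position of a free group factor in a matrix ultraproduct.

\begin{coralpha}[See \S\ref{subsec:embedding}]\label{cor:C}
Let $r\geq2$. Almost surely, the following holds for every free ultrafilter $\omega$. Let $M\cong L(\F_r)$ be generated by the Haar unitaries in the tracial ultraproduct $\cM=\prod_{N\to\omega}\M_N$. Then $L^2(\cM)\ominus L^2(M)$ is weakly contained in the coarse $M$-bimodule. In particular, $Q'\cap\cM\subseteq M$ for every von Neumann subalgebra $Q\subseteq M$ with no amenable direct summand, and every unitary of $\cM$ normalizing $M$ lies in $M$.
\end{coralpha}

Our argument does not address the stronger Conjecture 1.2 of \cite{HJKE26}, on existential embeddings. It also leaves two natural questions. One is whether Theorem \ref{thm:A} has an analog for random permutations. The other is whether Theorem \ref{thm:B} extends to the general Gaussian and deterministic matrices of \cite{JLNP25}, with operator-valued semicirculars acting on both sides in the limit.

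\tableofcontents

\section{Preliminaries}

\subsection{Left and right semicircular operators}

Write $[r]=\{1,\dots,r\}$. The full Fock space $\cF$ has as an orthonormal basis the words in the alphabet $[r]$. The empty word is denoted $\Omega$, and $e$ is the projection onto $\C\Omega$. The isometries $\ell_i$ and $\ell_i'$ add the letter $i$ at the left and right end of a word. Put
\[
s_i=\ell_i+\ell_i^*,\qquad s_i'=\ell_i'+(\ell_i')^*.
\]
We use the following standard facts \cite{VDN92,MS17}. The state $\tau=\ip{\,\cdot\,\Omega,\Omega}$ is a faithful trace on $\mathrm{W}^*(s)$, and the $s_i$ are free standard semicirculars. For a word $v$, the moment $\tau(v(s))$ counts the non-crossing pairings of the positions of $v$ that join only equal letters. Under the identification $\cF=L^2(\mathrm{W}^*(s))$, the operator $s_i'$ is right multiplication by $s_i$. Hence $s_i$ commutes with $s_j'$, and
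\begin{equation}\label{eq:twosided}
\ip{v(s)w(s')\Omega,\Omega}=\tau\big(v(s)w^{\rev}(s)\big),
\end{equation}
where $w^{\rev}$ is the word $w$ read backwards.

\subsection{The covariance operator}

A GUE matrix is a centered self-adjoint Gaussian matrix $X\in\M_N$ with $\E[X_{ab}X_{cd}]=\delta_{ad}\delta_{bc}/N$. Let $X^{(N)}=(X_1,\dots,X_r)$ consist of independent GUE matrices. The joint distribution for different $N$ is arbitrary. All traces $\tr$ are normalized. By Voiculescu's theorem, $\tr v(X^{(N)})\to\tau(v(s))$ almost surely for every word $v$ \cite[\S5.4]{AGZ10}.

Identify $\C^N\otimes\C^N$ with $\M_N$ so that $(A\otimes B)Y=AYB^T$. Then
\begin{equation}\label{eq:eta}
\eta^{(N)}:=\E[X\otimes X^T]
\end{equation}
is the covariance map $Y\mapsto\E[XYX]=\tr(Y)1$. Equivalently, it is the projection onto $N^{-1/2}\sum_j\delta_j\otimes\delta_j$.

\begin{lem}\label{lem:product}
Let $H$ and $K$ be Hilbert spaces, $\xi\in\C^N\otimes H$ and $\zeta\in\C^N\otimes K$. If $\eta^{(N)}$ acts on the two copies of $\C^N$, then $\norm{\eta^{(N)}(\xi\otimes\zeta)}\leq N^{-1/2}\norm{\xi}\norm{\zeta}$.
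\end{lem}

\begin{proof}
Write $\xi=\sum_j\delta_j\otimes\xi_j$ and $\zeta=\sum_j\delta_j\otimes\zeta_j$. The norm in question is $N^{-1/2}\norm{\sum_j\xi_j\otimes\zeta_j}$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The Akemann--Ostrand property}

Let $a_1,\dots,a_r$ be the generators of $\F_r$, and let $\norm{\cdot}_{\ess}$ denote the norm modulo compact operators.

\begin{thm}[\cite{AO75}]\label{thm:classicalAO}
For $r\geq2$ and $\alpha\in\C[\F_r\times\F_r]$, we have $\norm{\beta(\alpha)}_{\ess}=\norm{\alpha}_{\min}$. Hence the essential spectrum of $\beta(\alpha)$ is $\Spec_{\min}(\alpha)$.
\end{thm}

The inequality $\leq$ for all $r$ can be found in \cite[\S5.3]{BO08}. For the other inequality, take $x_n=a_1^na_2^n$. The length of $x_n^{-1}gx_n$ tends to infinity for each $g\neq1$, so the vector states of $\delta_{x_n}$ converge to the canonical trace of $\F_r\times\F_r$. They also converge to zero on compact operators.

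\section{Covariance polynomials on tensor powers}

Fix $k\geq1$ and signs $\sigma_1,\dots,\sigma_k\in\{+,-\}$. The elements of $[k]$ are called \emph{legs}.

\subsection{Covariance polynomials}

\begin{defi}
A \textbf{covariance polynomial} is a non-commutative polynomial in self-adjoint variables $x_{i,a}$, for $i\in[r]$ and $a\in[k]$, and $\eta_{ab}$, for $\sigma_a=+$ and $\sigma_b=-$. It is \textbf{plain} if no $\eta_{ab}$ occurs.

Its value $P(X^{(N)})$ is the following operator on $(\C^N)^{\otimes k}$. The variable $x_{i,a}$ acts on leg $a$, as $X_i$ if $\sigma_a=+$ and as $X_i^T$ if $\sigma_a=-$. The variable $\eta_{ab}$ acts as $\eta^{(N)}$ on legs $a$ and $b$.
\end{defi}

\subsection{The limiting models}

\begin{defi}\label{def:limit}
A \textbf{matching} is a partition $\mu$ of $[k]$ into singletons and pairs of legs with opposite signs. Define $P(s;\mu)$ on $\bigotimes_{V\in\mu}\cF$ as follows.
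\begin{itemize}
\item The variable $x_{i,a}$ acts on the factor of the block containing $a$, as $s_i$ if $\sigma_a=+$ and as $s_i'$ if $\sigma_a=-$.
\item If $\{a,b\}\in\mu$, then $\eta_{ab}$ acts as $e$ on that factor. Otherwise $\eta_{ab}$ acts as $0$.
\end{itemize}
Set $\norm{P}_{\free}=\max_\mu\norm{P(s;\mu)}$.
\end{defi}

\begin{ex}
Take $k=2$ with signs $(+,-)$. The monomial $x_{1,1}\eta_{12}x_{2,2}x_{3,1}$ evaluates to the map $A\mapsto X_1\tr(X_3AX_2)$ on $\M_N$. There are two matchings. The pair gives the trivial bimodule $\cF$, with $\eta_{12}=e$. The two singletons give the coarse bimodule $\cF\otimes\cF$, with $\eta_{12}=0$.
\end{ex}

We will need to enlarge the alphabet without changing the norm.

\begin{lem}\label{lem:enlarge}
The value of $\norm{P}_{\free}$ is unchanged if $P$ is regarded as a covariance polynomial over a larger alphabet.
\end{lem}

\begin{proof}
A word that contains a new letter factors uniquely as $uvu'$, where $u$ and $u'$ are words in $[r]$ and $v$ begins and ends with a new letter. For fixed $v$, these words span a copy of $\cF\otimes\cF$. On it, $s_i$, $s_i'$ and $e$ act as $s_i\otimes1$, $1\otimes s_i'$ and $0$, for $i\in[r]$. The remaining words span $\cF$. So the new model for $\mu$ is a direct sum of old models for matchings obtained by splitting some pairs of $\mu$, and the old model for $\mu$ itself occurs.
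\end{proof}

\section{Proof of the moment bound}

This section proves the following estimate.

\begin{prop}\label{prop:moment}
For every plain polynomial $P$ there are constants $C,\kappa\geq1$ such that
\[
\E\norm{P(X^{(N)})}^{2q}\leq N^{k+1}\norm{P}_{\free}^{2q}
\]
for all positive integers $q$ and $N$ with $(Cq)^\kappa\leq N/2$.
\end{prop}

Put $Q=P^*P$, so that $\norm{Q}_{\free}=\norm{P}_{\free}^2$. Variables on different legs commute in all of our models. We may therefore write
\[
Q=\sum_{w\in W}c_w\,w_1\otimes\dots\otimes w_k,
\]
where $W$ is a finite set of $k$-tuples of words, which we call monomials. Let $d\geq1$ bound the total length of each monomial. We may assume that some $c_w$ is nonzero. Then $\norm{Q}_{\free}>0$, as one sees from the matching with no pairs and the linear independence of the vectors $v(s)\Omega$.

\subsection{Wick expansion}

The terms of $Q^q$ are indexed by sequences $\bw=(w^1,\dots,w^q)\in W^q$, with coefficients $c_{\bw}=\prod_tc_{w^t}$. Leg $a$ carries the word $w^1_a\cdots w^q_a$. Let $\Lambda=\Lambda(\bw)$ be the set of all positions in these $k$ words. A position $x$ has a letter, a leg, the sign $\sigma(x)$ of that leg, and a \emph{time} $t(x)\in[q]$ recording the monomial it comes from. At most $d$ positions have any given time.

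Define a permutation $\gamma$ of $\Lambda$ that moves cyclically one step forward on positive legs and one step backward on negative legs. On each nonempty leg, the step that wraps around from one end of the word to the other is the \emph{seam}. A \emph{pairing} is an involution $\pi$ of $\Lambda$ that has no fixed points and preserves letters. Writing $\#$ for the number of cycles, define its \emph{defect} by
\[
D(\pi)=\tfrac12|\Lambda|+\#\gamma-\#(\pi\gamma).
\]

\begin{lem}\label{lem:Wick}
We have $\E\tr Q(X^{(N)})^q=\sum_{\bw}c_{\bw}\sum_\pi N^{-D(\pi)}$.
\end{lem}

\begin{proof}
This is the usual genus expansion \cite{MS17}. Since $\tr v(X^T)=\tr v^{\rev}(X)$, the trace of the term $\bw$ is
\[
N^{-\#\gamma}\sum_{j:\Lambda\to[N]}\ \prod_{x\in\Lambda}(X_{i(x)})_{j(x),j(\gamma x)},
\]
where $i(x)$ is the letter at $x$. In Wick's formula, a pairing $\pi$ contributes $N^{-|\Lambda|/2}$ for each $j$ with $j\circ\gamma=j\circ\pi$. There are $N^{\#(\gamma\pi)}=N^{\#(\pi\gamma)}$ such maps.
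\end{proof}

\subsection{Cores and skeletons}

Fix $\bw$ and $\pi$. If $\pi x=\gamma x$, we may \emph{delete} the pair $\{x,\gamma x\}$ and let $\gamma$ skip the deleted positions. Distinct deletable pairs are disjoint, and deleting one leaves the others deletable. So repeated deletion ends at a set $\Lambda_0$ that does not depend on the order. We call it the \emph{core}, and denote the induced permutation by $\gamma_0$.

For $x\in\Lambda_0$, the \emph{gap} $G(x)$ is the stretch of the leg from $x$ to $\gamma_0x$. Its endpoints are $x$ and $\gamma_0x$, and its interior is a possibly empty string of deleted positions. By undoing the deletions one at a time, we see that $\pi$ restricts to a non-crossing pairing on the interior of each gap, and on each leg that misses the core.

Let $\phi=\pi\gamma_0$, a permutation of $\Lambda_0$. It has no fixed points, because nothing more can be deleted.

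\begin{lem}\label{lem:defect}
We have
\[
D(\pi)=\#\gamma_0+\sum_{\text{cycles }O\text{ of }\phi}\left(\tfrac12|O|-1\right).
\]
In particular, $D(\pi)$ is a nonnegative integer.
\end{lem}

\begin{proof}
The right side is the defect of the core, so it suffices to check that deleting $\{x,y\}$, with $y=\gamma x=\pi x$, preserves the defect. Suppose first that the leg has no other positions. Then $x$ and $y$ are both fixed by $\pi\gamma$, and the quantities $|\Lambda|/2$, $\#\gamma$ and $\#(\pi\gamma)$ drop by $1$, $1$ and $2$. Otherwise the fixed point $x$ of $\pi\gamma$ disappears, and $y$ is skipped in the cycle through $\gamma^{-1}x$. The three quantities then drop by $1$, $0$ and $1$.
\end{proof}

A cycle $\{x,y\}$ of length two means that $\pi x=\gamma_0y$ and $\pi\gamma_0x=y$. Thus the gaps $G(x)$ and $G(y)$ face each other between two parallel chords. Put $\Delta(x)=t(x)-t(\pi x)$.

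\begin{defi}
A cycle of $\phi$ is \textbf{regular} if all of the following hold:
\begin{enumerate}[(i)]
\item it has length two, say $\{x,y\}$;
\item neither $G(x)$ nor $G(y)$ contains a seam;
\item if $\sigma(x)=\sigma(y)$, then $\Delta(x)\Delta(\gamma_0x)>0$.
\end{enumerate}
The gap $G(x)$ is \textbf{regular} if the cycle of $x$ is regular, and \textbf{exceptional} otherwise. A \textbf{mark} is an endpoint of an exceptional gap.
\end{defi}

Condition (iii) is symmetric, since $\Delta(y)=-\Delta(\gamma_0x)$ and $\Delta(\gamma_0y)=-\Delta(x)$. The set of marks is $\pi$-invariant, since $\pi\gamma_0x=\phi x$ and $\pi x=\gamma_0\phi^{-1}x$.

\begin{lem}\label{lem:marks}
There are at most $\kappa(D(\pi)+1)$ marks, where $\kappa=12k(d+2)$.
\end{lem}

\begin{proof}
Write $D=D(\pi)$. If $|O|\geq3$, then $|O|\leq6(|O|/2-1)$. So at most $6D$ gaps fail (i), by Lemma \ref{lem:defect}. At most $2k$ further gaps fail (ii). Cutting at all these gaps, which include every gap with a seam, divides the core into at most $6D+2k$ strings.

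Consider one string $x_1,\dots,x_n$, with $x_{j+1}=\gamma_0x_j$. For $j<n$ we have $\gamma_0\pi x_{j+1}=\pi x_j$, and this step does not cross a seam. In particular, all the $\pi x_j$ lie on one leg. Condition (iii) can fail only if that leg has the same sign as the leg of the string. In that case $t(x_j)$ and $t(\pi x_j)$ are monotone in opposite directions, so $\Delta(x_j)$ is monotone. All the $x_j$ at which it vanishes have the same time, so there are at most $d$ of them. Hence (iii) fails for at most $d+1$ gaps in the string.

In total there are at most $(d+2)(6D+2k)$ exceptional gaps, each with at most two endpoints.
\end{proof}

\begin{defi}
The \textbf{skeleton} of $(\bw,\pi)$ consists of:
\begin{itemize}
\item the set $T\subseteq[q]$ of times of marks, and the monomials $w^t$ for $t\in T$;
\item the positions of the marks within these monomials, and the restriction of $\pi$ to the marks;
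\item for each mark $x$, a flag saying whether $G(x)$ is exceptional.
\end{itemize}
A sequence in $W^q$ is \textbf{compatible} with the skeleton if it has the prescribed monomials at the times in $T$.
\end{defi}

The marks divide the legs into \emph{arcs}. The arc after a mark $x$ consists of the positions strictly between $x$ and the next mark $x^+$ in the direction of $\gamma$. Call it \emph{closed} if $G(x)$ is exceptional, in which case it is the interior of $G(x)$. Otherwise call it \emph{open}. A leg without marks misses the core, and we count it as a single closed arc. Each mark is an endpoint of at most one open arc.

\begin{lem}\label{lem:partner}
Suppose that the arc from $x$ to $x^+$ is open. Then there is a different open arc from $\pi x^+$ to $\pi x$, called its partner. Neither contains a seam. If their legs have the same sign, then the closed time intervals spanned by their endpoints are disjoint.
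\end{lem}

\begin{proof}
List the core positions from $x$ to $x^+$ as $x_1,\dots,x_n$. For $j<n$ the gap $G(x_j)$ is regular. Hence so is the facing gap, which runs from $\pi x_{j+1}$ to $\pi x_j$. Thus $\pi x_n,\dots,\pi x_1$ are the core positions along an open arc, endpoints included, and there is no seam in either arc. If the arcs coincided, then $\pi x_j=x_{n+1-j}$, and the middle of the list would give a fixed point of $\pi$ or a deletable pair.

If the signs agree, then by (iii) the numbers $\Delta(x_j)$ are all positive or all negative. Since $t(x_j)$ and $t(\pi x_j)$ are monotone in opposite directions, one sequence attains its maximum at an index where the other attains its minimum. So one time interval lies strictly before the other.
\end{proof}

A \emph{cell} is either a closed arc or the union of two partner arcs. Order each arc by $\gamma$, and order a union by putting one arc after the other. Cyclic rotations of this order will not matter. The arcs, their types and their partners are determined by the skeleton. So cells make sense for every compatible sequence.

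\begin{lem}\label{lem:cells}
Let $S$ be the skeleton of some pairing, and let $\bw$ be any sequence compatible with $S$. A pairing of $\Lambda(\bw)$ has skeleton $S$ if and only if it agrees with $S$ on the marks and restricts to a non-crossing pairing of each cell. Its defect then depends only on $S$.
\end{lem}

\begin{proof}
Suppose that the pairing has skeleton $S$. It is non-crossing on the interior of each gap and on each leg without marks. By the proof of Lemma \ref{lem:partner}, the core chords joining two partner arcs are nested. So the pairing is non-crossing on each cell.

Conversely, let $\pi$ agree with $S$ on the marks and be non-crossing on each cell. A chord with both ends in one arc encloses only chords of the same kind. So all such chords can be deleted, innermost first. What remains are the marks of $S$ and, for each pair of partner arcs, a nested family of chords joining them.

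No further deletion is possible. The endpoints of a closed arc are not paired with each other, because they were consecutive in the core of the pairing that produced $S$. A remaining position in an open arc, endpoints included, is paired into the partner arc, which is disjoint from it. So the remaining positions form the core of $\pi$.

If the arc after a mark $x$ is closed, then $\phi x=\pi x^+$ is prescribed by $S$. So the cycles through these gaps are the same as for the pairing that produced $S$. They are still not regular, because (i)--(iii) involve only the marks. Every other gap lies within an open arc and faces a gap within the partner arc. These two gaps form a cycle of length two, which satisfies (ii) and (iii) by Lemma \ref{lem:partner}. Thus $\pi$ has skeleton $S$.

Finally, $\#\gamma_0$ is the number of legs with marks, and regular cycles contribute nothing in Lemma \ref{lem:defect}. So $S$ determines the defect.
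\end{proof}

\subsection{Bounds for a fixed skeleton}

Write $D(S)$ for the defect of a skeleton $S$, and let $n(S,\bw)$ be the number of pairings of $\Lambda(\bw)$ with skeleton $S$. Set
\[
K=\max\Big(1,\ 2^d\max_{w\in W}|c_w|\big/\norm{Q}_{\free}\Big).
\]

\begin{lem}\label{lem:skeletonbound}
If $S$ has $p$ marks, then $\left|\sum_{\bw}c_{\bw}\,n(S,\bw)\right|\leq K^p\norm{Q}_{\free}^q$.
\end{lem}

\begin{proof}
Let $H$ be the tensor product of one copy of $\cF$ for each cell, with vacuum vector $\boldsymbol{\Omega}$. Fix a compatible $\bw$. To each mark assign the identity operator on $H$. To any other position, with letter $i$, assign $s_i$ if its sign is positive and $s_i'$ if its sign is negative, acting on the factor of its cell. Let $Z_t(w^t)$ be the product of the operators assigned at time $t$, taken leg by leg and in the order of each word.

We claim that
\begin{equation}\label{eq:transfer}
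n(S,\bw)=\ip{Z_1(w^1)\cdots Z_q(w^q)\boldsymbol{\Omega},\boldsymbol{\Omega}}.
\end{equation}
By Lemma \ref{lem:cells}, the left side is the product over the cells of $\tau(v(s))$, where $v$ is the word read along the cell. The right side is also a product over the cells, and we compare the factors.
\begin{itemize}
\item For a closed arc, the operators appear in the order of the word on that leg. On a positive leg this is a cyclic rotation of $v$, and on a negative leg it is a cyclic rotation of $v^{\rev}$. By \eqref{eq:twosided} and traciality, the factor is $\tau(v(s))$.
\item For partner arcs with opposite signs, one arc contributes operators $s_i$ and the other contributes operators $s_j'$. These commute, so they can be separated, and \eqref{eq:twosided} gives $\tau(v(s))$.
\item For partner arcs with equal signs, all operators of one arc precede all operators of the other, by Lemma \ref{lem:partner}. So the computation for a closed arc applies.
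\end{itemize}
This proves \eqref{eq:transfer}.

Now let $t\notin T$. On each leg, all positions at time $t$ lie in one arc, and that arc depends only on $S$ and $t$. Two legs use the same cell at time $t$ only if their arcs are partners. Then $t$ lies in the time intervals of both arcs, so the legs have opposite signs by Lemma \ref{lem:partner}. Hence the cells used at time $t$ define a matching $\mu_t$, and up to the order of the tensor factors,
\[
\sum_{w\in W}c_wZ_t(w)=Q(s;\mu_t)\otimes1.
\]
This operator has norm at most $\norm{Q}_{\free}$. For $t\in T$, the operator $c_{w^t}Z_t(w^t)$ is prescribed by $S$ and has norm at most $K\norm{Q}_{\free}$.

Multiply \eqref{eq:transfer} by $c_{\bw}$ and sum over $w^t\in W$ separately for each $t\notin T$. Since $|T|\leq p$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
A skeleton can be specified by listing its marks pair by pair, giving for each mark its time, its monomial, its position in the monomial and its flag. There are at most $2q|W|d$ choices per mark. Allowing blank entries, we find that there are at most $(3q|W|d)^p$ skeletons with at most $p$ marks.

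Put $C=3K|W|d$. Lemmas \ref{lem:Wick}, \ref{lem:marks} and \ref{lem:skeletonbound} give
\[
\E\tr Q(X^{(N)})^q=\sum_SN^{-D(S)}\sum_{\bw}c_{\bw}\,n(S,\bw)\leq\norm{Q}_{\free}^q\sum_{D\geq0}N^{-D}(Cq)^{\kappa(D+1)}.
\]
If $(Cq)^\kappa\leq N/2$, the last series is at most $2(Cq)^\kappa\leq N$. To finish, use $\norm{P(X^{(N)})}^{2q}\leq N^k\tr Q(X^{(N)})^q$.
\end{proof}

\section{Proof of strong convergence}

The lower bound in Theorem \ref{thm:B} comes from explicit test vectors. For the upper bound, we express a covariance polynomial as the conditional expectation of a plain polynomial in more variables, and apply Proposition \ref{prop:moment}.

\subsection{Lower bounds for operator norms}

\begin{lem}\label{lem:lower}
Almost surely, $\liminf_{N\to\infty}\norm{P(X^{(N)})}\geq\norm{P}_{\free}$ for every covariance polynomial $P$.
\end{lem}

\begin{proof}
Proposition \ref{prop:moment} and the Borel--Cantelli lemma show that the norms $\norm{X_i}$ are almost surely bounded. Work on the event where this holds and all traces of words converge.

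Fix a matching $\mu$. For each singleton of $\mu$, add an auxiliary copy of $\C^N$ on which nothing acts. This does not change norms. The whole space becomes $\bigotimes_{V\in\mu}\M_N$, with positive legs acting on the left and negative legs on the right. Let $\xi_N=\bigotimes_V1$ and $\xi=\bigotimes_V\Omega$. We claim that
\begin{equation}\label{eq:states}
\ip{Y(X^{(N)})\xi_N,\xi_N}\to\ip{Y(s;\mu)\xi,\xi}
\end{equation}
for every covariance polynomial $Y$. We may take $Y$ to be a product of variables.

Suppose that every $\eta_{ab}$ in $Y$ has $\{a,b\}\in\mu$. Each of them replaces one tensor factor by its trace. So the two sides of \eqref{eq:states} are the same product of traces of words, evaluated at $X^{(N)}$ and at $s$. Otherwise $Y(s;\mu)=0$. Apply the variables of $Y$ to $\xi_N$ one at a time. The vector stays a product over the blocks until we reach the first $\eta_{ab}$ with $\{a,b\}\notin\mu$. Lemma \ref{lem:product} then gives $\norm{Y(X^{(N)})\xi_N}=O(N^{-1/2})$. This proves \eqref{eq:states}.

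Applying \eqref{eq:states} to $Y^*Y$ and to $Y^*P^*PY$ yields
\[
\norm{P(s;\mu)Y(s;\mu)\xi}\leq\Big(\liminf_{N\to\infty}\norm{P(X^{(N)})}\Big)\norm{Y(s;\mu)\xi}.
\]
The vectors $Y(s;\mu)\xi$ are dense, so the lemma follows.
\end{proof}

\subsection{Replacing covariance operators by averages}

The next proposition is the averaging argument of \cite[\S4.2]{JLNP25}, adapted to operators on tensor powers.

\begin{prop}\label{prop:average}
Let $P$ be a covariance polynomial and $\varepsilon>0$. There is a plain polynomial $\widetilde P$ over a larger finite alphabet such that $\norm{\widetilde P}_{\free}\leq\norm{P}_{\free}+\varepsilon$ and, for every $N$,
\begin{equation}\label{eq:conditional}
P(X^{(N)})=\E\big[\widetilde P(\widetilde X^{(N)})\,\big|\,X^{(N)}\big].
\end{equation}
Here $\widetilde X^{(N)}$ extends $X^{(N)}$ by independent GUE matrices.
\end{prop}

\begin{proof}
Take disjoint sets $J_1,J_2,\dots$ of $n$ new letters each. In every term of $P$, if the $l$th occurrence of a covariance variable is $\eta_{ab}$, replace it by
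\[
\frac1n\sum_{j\in J_l}x_{j,a}x_{j,b}.
\]
This defines $\widetilde P$, and only finitely many sets $J_l$ are used. The averages inserted in one term are independent of one another and of $X^{(N)}$. By \eqref{eq:eta}, each has the replaced operator as its mean. This gives \eqref{eq:conditional}.

Next we show that in every limiting model, each average is within $4/\sqrt n$ of the variable it replaces. For isometries $v_j$ with orthogonal ranges, $\norm{\sum_jv_jy_j}^2=\norm{\sum_jy_j^*y_j}$. If $\{a,b\}\in\mu$, the relation $\ell_j^*\ell_j'=\ell_j'\ell_j^*+e$ gives
\[
\sum_{j\in J_l}s_js_j'-ne=\sum_j\ell_js_j'+\sum_j\ell_j'\ell_j^*+\Big(\sum_j\ell_j'\ell_j\Big)^*,
\]
which has norm at most $2\sqrt n+\sqrt n+\sqrt n$. If $\{a,b\}\notin\mu$, then $\sum_js_j\otimes s_j'$ is the sum of $\sum_j\ell_j\otimes s_j'$ and its adjoint, so it has norm at most $4\sqrt n$.

Making the replacements one at a time, we get $\norm{\widetilde P-P}_{\free}\leq C_P/\sqrt n$, with $C_P$ independent of $n$. Take $n$ large and apply Lemma \ref{lem:enlarge}.
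\end{proof}

\subsection{Convergence of operator norms}

\begin{thm}[Theorem \ref{thm:B} for GUE matrices]\label{thm:strong}
Almost surely, $\lim_{N\to\infty}\norm{P(X^{(N)})}=\norm{P}_{\free}$ for every covariance polynomial $P$.
\end{thm}

\begin{proof}
Fix $P$ and $\varepsilon>0$. Take $\widetilde P$ from Proposition \ref{prop:average}, and let $C$ and $\kappa$ be its constants in Proposition \ref{prop:moment}. For large $N$, put $q=\lfloor C^{-1}(N/2)^{1/\kappa}\rfloor$. By \eqref{eq:conditional} and Jensen's inequality,
\[
\E\norm{P(X^{(N)})}^{2q}\leq\E\norm{\widetilde P(\widetilde X^{(N)})}^{2q}\leq N^{k+1}(\norm{P}_{\free}+\varepsilon)^{2q}.
\]
Therefore
\[
\mathbb{P}\left(\norm{P(X^{(N)})}\geq\norm{P}_{\free}+2\varepsilon\right)\leq N^{k+1}\left(\frac{\norm{P}_{\free}+\varepsilon}{\norm{P}_{\free}+2\varepsilon}\right)^{2q},
\]
which is summable in $N$. By the Borel--Cantelli lemma, almost surely $\limsup_N\norm{P(X^{(N)})}\leq\norm{P}_{\free}$ for all $P$ with coefficients in $\mathbb{Q}+i\mathbb{Q}$. Approximating the coefficients extends this to all $P$. Lemma \ref{lem:lower} gives the reverse inequality.
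\end{proof}

\section{Applications}

\subsection{Haar unitary matrices}

Let $\lambda$ and $\rho$ be the left and right regular representations of $\F_r$. A \emph{covariance polynomial over $\F_r^k$} is a polynomial in the elements of $\F_r^k$ and the variables $\eta_{ab}$. To define $P(U^{(N)})$, let the $a$th copy of $\F_r$ act on leg $a$ by $g\mapsto U(g)$ or $g\mapsto\overline{U(g)}$, according to whether $\sigma_a$ is $+$ or $-$. Define $\norm{P}_{\free}$ as in Definition \ref{def:limit}, with $(\ell^2(\F_r),\lambda,\rho,\delta_1)$ in place of $(\cF,s,s',\Omega)$.

\begin{cor}[Theorem \ref{thm:B} for Haar unitaries]\label{cor:Haar}
Almost surely, $\norm{P(U^{(N)})}\to\norm{P}_{\free}$ for every covariance polynomial $P$ over $\F_r^k$.
\end{cor}

\begin{proof}
We use the coupling of Collins and Male \cite{CM14}. Let $F:\R\to[0,1]$ be the distribution function of the standard semicircle law, and put $f=\exp(2\pi\sqrt{-1}F)$.

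After enlarging the probability space, write $U_i=V_i\operatorname{diag}(e^{2\pi\sqrt{-1}\theta_j})V_i^*$. Here $0\leq\theta_1\leq\dots\leq\theta_N<1$, and $V_i$ is Haar distributed and independent of the $\theta_j$. Let $y_1\leq\dots\leq y_N$ be an independent GUE spectrum, and put $X_i=V_i\operatorname{diag}(y_j)V_i^*$. Doing this independently for each $i$ produces a GUE tuple. The empirical distribution functions of the $\theta_j$ and of the $y_j$ converge uniformly almost surely. Hence $\max_j|\theta_j-j/N|$ and $\max_j|F(y_j)-j/N|$ tend to zero, and $\norm{U_i-f(X_i)}\to0$. Taking complex conjugates gives $\norm{\overline{U_i}-\bar f(X_i^T)}\to0$.

The operators $f(s_i)$ are free Haar unitaries that generate $\mathrm{W}^*(s)$. They identify $(\cF,\Omega)$ with $(\ell^2(\F_r),\delta_1)$, so that $f(s_i)=\lambda(a_i)$ and $\bar f(s_i')=\rho(a_i)$. Eventually $\norm{X_i}\leq3$. Approximate $f$ uniformly on $[-3,3]$ by polynomials and apply Theorem \ref{thm:strong}.
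\end{proof}

\begin{ex}
If all signs are positive, the only matching consists of singletons. So the representations $(g_1,\dots,g_k)\mapsto U(g_1)\otimes\dots\otimes U(g_k)$ converge strongly to the regular representation of $\F_r^k$, although every leg carries the same sample. Using disjoint sets of generators on the different legs recovers the known theorem for independent samples.
\end{ex}

\subsection{The random Akemann--Ostrand property}\label{subsec:AO}

Let $r\geq2$. Let $\Pi_R$ be the projection of $\ell^2(\F_r)$ onto the span of the words of length at most $R$. Define $J_{N,R}:\ell^2(\F_r)\to\M_N$ by $J_{N,R}\delta_g=U(g)$ if $|g|\leq R$, and $J_{N,R}\delta_g=0$ otherwise. Its range is $\mathcal{E}_{N,R}$.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Corollary \ref{cor:Haar} with $k=2$ and signs $(+,-)$. Extend $\beta_N$ and $\beta$ to covariance polynomials by sending $\eta_{12}$ to $\eta^{(N)}$ and to $\Pi_0$. By Theorem \ref{thm:classicalAO}, the model with two singletons is the quotient of the model $\beta$ by the compact operators. So the maximum over matchings is attained at $\beta$, and almost surely
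\begin{equation}\label{eq:twolegs}
\norm{\beta_N(P)}\to\norm{\beta(P)}\qquad\text{for all covariance polynomials }P.
\end{equation}
This contains (1).

The covariance polynomial $(g,1)\eta_{12}(h^{-1},1)$ is sent by $\beta$ to the matrix unit taking $\delta_h$ to $\delta_g$. It is sent by $\beta_N$ to the map $A\mapsto\tr(U(h)^*A)U(g)$. Hence for every bounded operator $B$ on $\ell^2(\F_r)$, there is a covariance polynomial $B_R$ with
\begin{equation}\label{eq:finiterank}
\beta(B_R)=\Pi_RB\Pi_R,\qquad\beta_N(B_R)=J_{N,R}BJ_{N,R}^*.
\end{equation}
Almost surely $\tr U(g)\to0$ for all $g\neq1$, so $J_{N,R}^*J_{N,R}\to\Pi_R$ in norm. It follows that $J_{N,R}J_{N,R}^*$ differs from the projection onto $\mathcal{E}_{N,R}$ by $o(1)$ in norm. Applying \eqref{eq:twolegs} to $\alpha(1-B_R)$, with $B$ the identity, gives
\[
\lim_{N\to\infty}\norm[\big]{\beta_N(\alpha)|_{\mathcal{E}_{N,R}^\perp}}=\norm{\beta(\alpha)(1-\Pi_R)}.
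\]
As $R\to\infty$, the right side decreases to $\norm{\beta(\alpha)}_{\ess}=\norm{\alpha}_{\min}$. This proves (2), and with it \eqref{eq:conjecture}.

Now let $\alpha=\alpha^*$. By polynomial approximation, $\norm{\psi(\beta_N(\alpha))}\to\norm{\psi(\beta(\alpha))}$ for every continuous function $\psi$. This implies Hausdorff convergence of the spectra. By Theorem \ref{thm:classicalAO}, the point $z$ is outside the essential spectrum of $\beta(\alpha)$. So it is an isolated eigenvalue, and its spectral projection $p$ has finite rank $m$.

Take $\varepsilon$ so small that $z$ is the only point of $\Spec\beta(\alpha)$ in $[z-3\varepsilon,z+3\varepsilon]$. Choose a continuous $\psi$ that equals $1$ on $[z-\varepsilon,z+\varepsilon]$ and is supported in $[z-2\varepsilon,z+2\varepsilon]$. For large $N$, the operator $p_N=\psi(\beta_N(\alpha))$ is the spectral projection for $(z-\varepsilon,z+\varepsilon)$. By \eqref{eq:twolegs}, \eqref{eq:finiterank} and polynomial approximation of $\psi$,
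\begin{equation}\label{eq:eigenvectors}
\lim_{N\to\infty}\norm{p_N-J_{N,R}\,p\,J_{N,R}^*}=\norm{p-\Pi_Rp\Pi_R}.
\end{equation}
The right side tends to zero as $R\to\infty$. Fix $R$ for which it is less than $1/4$. The ordered eigenvalues of $J_{N,R}pJ_{N,R}^*$ converge to those of $\Pi_Rp\Pi_R$. Thus, for large $N$, exactly $m$ of them exceed $3/4$ and the others vanish. By Weyl's inequality, $p_N$ has rank $m$. This proves (3).
\end{proof}

Equation \eqref{eq:eigenvectors} also identifies the outlying eigenvectors. Up to a small error, they are obtained by truncating the eigenvectors of $\beta(\alpha)$ and substituting $U$ for the generators.

\begin{ex}[Twisted quantum expanders]
Let $\theta$ be an automorphism of $\F_r$. By Theorem \ref{thm:A}, the representations $g\mapsto U(\theta(g))\otimes\overline{U(g)}$ converge strongly to the permutation representation of the twisted conjugation action $g\cdot x=\theta(g)xg^{-1}$. This limit weakly contains the regular representation, by Theorem \ref{thm:classicalAO}. It is weakly contained in the regular representation exactly when all stabilizers are amenable. So these representations converge strongly to $\lambda$ if and only if every automorphism in the outer class of $\theta$ has trivial or cyclic fixed subgroup.

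For $\theta=\mathrm{id}$, only $x=1$ has a nonamenable stabilizer. Inserting $1-\eta_{12}$ in \eqref{eq:twolegs} then recovers the theorem of \cite{BC24} for $U\otimes\overline U$.
\end{ex}

\subsection{The random embedding of a free group factor}\label{subsec:embedding}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By \cite[Theorem 1.3(1)]{HJKE26}, the conjecture \eqref{eq:conjecture} is equivalent to the statement that almost surely, for every $\omega$, the bimodule $L^2(\cM)\ominus L^2(M)$ is weakly contained in the coarse one. So the first assertion follows from Theorem \ref{thm:A}.

Let $Q\subseteq M$ have no amenable direct summand, and let $\theta:Q\to M$ be a trace-preserving embedding. Suppose that $x\in\cM$ satisfies $\theta(y)x=xy$ for all $y\in Q$. Regard $L^2(\cM)\ominus L^2(M)$ as a $Q$-bimodule, with left action through $\theta$. It is weakly contained in the coarse $Q$-bimodule, and $x-E_M(x)$ is a central vector in it. A nonzero central vector generates a copy of the trivial bimodule $L^2(Qz)$ for some nonzero central projection $z\in Q$. This would make $Qz$ amenable \cite{Con76}. Hence $x\in M$.

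Taking $\theta$ to be the inclusion gives the statement on commutants. Taking $Q=M$ and $\theta=\operatorname{Ad}x$ gives the statement on normalizers.
\end{proof}

\end{document}
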